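\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Ord}{\mathcal O}
\newcommand{\spinc}{\mathfrak s}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\HFi}{HF^\infty}
\newcommand{\HCi}{HC^\infty}
\newcommand{\hf}{\mathrm{hf}}
\newcommand{\hc}{\mathrm{hc}}
\newcommand{\Tors}{\mathrm{Tors}}

\title{Heegaard Floer Homology and the Triple Cup Product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture of Ozsv\'ath and Szab\'o that the Heegaard
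Floer group $\HFi$ of a three-manifold is computed by contraction with
the triple cup product. For a given manifold the conjecture can fail
at only finitely many primes, and every finite set of primes occurs.
In our examples, it holds at a prime exactly when an associated
polynomial splits modulo that prime.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}

Let $Y$ be a closed, connected, oriented three-manifold, and let
$\spinc$ be a $\SpinC$ structure on $Y$ whose first Chern class is
torsion. The subject of this paper is the Heegaard Floer group
$\HFi(Y,\spinc)$, which agrees with $HF^+(Y,\spinc)$ in all
sufficiently large degrees. A conjecture of Ozsv\'ath and Szab\'o
expresses it in terms of the cup product on $Y$. We show that this
conjecture is false, and we determine the sets of primes at which it can
fail. Before stating the results, we recall the torus on which the
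question lives, and then the conjecture itself.

In~\cite{Theta}, the precursor of Heegaard Floer homology, a Heegaard
splitting of $Y$ gives two tori in the Jacobian of the splitting
surface, and an invariant is extracted from the way they meet the theta
divisor. For torsion $\spinc$, the two tori intersect in a copy of
$$\T=H^1(Y;\R)/H^1(Y;\Z).$$
This torus carries a family of Dirac operators. The family has no
spectral flow, a fact which underlies the wall-crossing argument
of~\cite{Theta}. The next term of its index is three-dimensional.
Writing $H=H^1(Y;\Z)$, it is the {\em triple cup product}
$$\mu_Y\in\Lambda^3H^*=H^3(\T;\Z),\qquad
\mu_Y(a,b,c)=\langle a\cup b\cup c,[Y]\rangle .$$

With totally twisted coefficients, $\HFi(Y,\spinc)$ is
$\Z[U,U^{-1}]$ (see~\cite[Theorem~10.12]{Properties}). There is
therefore a universal coefficients spectral sequence from
$\Lambda^*H\otimes\Z[U,U^{-1}]$ to $\HFi(Y,\spinc)$, whose first
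possible differential is $d_3$.

\begin{conj}[{\cite[Conjecture~4.10]{Plumbed}}]
\label{conj:OS}
The differential $d_3$ is contraction with $\mu_Y$, times $U^{-1}$, and
all subsequent differentials vanish.
\end{conj}

The homology of this contraction is the {\em cup homology} $\HCi(Y)$,
studied by Mark~\cite{Mark}. For a field $\F$, let $\hf(Y;\F)$ and
$\hc(Y;\F)$ be the ranks over $\F[U,U^{-1}]$ of $\HFi(Y,\spinc;\F)$ and
$\HCi(Y;\F)$. The first rank does not depend on the torsion structure
$\spinc$, and it is at most the second (see Section~\ref{sec:Twisted}).
Let
$$S(Y)=\{p\text{ prime}\ \big|\ \hf(Y;\F_p)<\hc(Y;\F_p)\}.$$
The conjecture, with field coefficients, says that $S(Y)$ is empty.

\begin{theorem}
\label{thm:Primes}
Every prime $p\in S(Y)$ satisfies $2p\leq b_1(Y)$. Conversely, if $S$
is any non-empty finite set of primes, with largest element $q$, then
there is a three-manifold $Y$ with $H_1(Y;\Z)\cong\Z^{8q-2}$ and
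$S(Y)=S$.
\end{theorem}

In particular, the least Betti number of a counterexample at the prime
$p$ lies between $2p$ and $8p-2$. Whenever $S(Y)$ is non-empty, the
universal coefficient theorem shows that the integral groups
$\HFi(Y,\spinc)$ and $\HCi(Y)$ are not isomorphic. The failure cannot be
attributed to extension problems:

\begin{theorem}
\label{thm:Integral}
Conjecture~\ref{conj:OS} is false over $\Z$.
\end{theorem}

The examples come from arithmetic. Let $f\in\Z[t]$ be a monic
polynomial of degree $d\geq1$, let $\Ord=\Z[t]/(f)$, and fix $m\geq1$. On
the lattice $H=\Ord\oplus\Ord^m\oplus\Ord^m$, consider the alternating
trilinear form which vanishes whenever two arguments lie in the same one
of the three summands, and which is given by
$$\mu(x,z,a)=\sum_{j=1}^m\mathrm{Tr}_{\Ord/\Z}(x\,z_j\,a_j)$$
when $x$, $z$, $a$ lie in the first, second and third summands
respectively. By Sullivan's construction~\cite{Sullivan}, there is a
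three-manifold $Y(f,m)$ with torsion-free homology whose triple cup
product is $\mu$. Its first Betti number is $d(2m+1)$. It may be taken
to be hyperbolic, since every three-manifold is homology cobordant to a
hyperbolic one~\cite{Myers}.

\begin{theorem}
\label{thm:Split}
Let $p$ be a prime modulo which $f$ has no repeated roots, and let
$Y=Y(f,m)$.
\begin{enumerate}
\item If $f$ is a product of linear factors modulo $p$, then
$\hf(Y;\F_p)=\hc(Y;\F_p)$.
\item If it is not, and $m\geq 2p-1$, then $\hf(Y;\F_p)<\hc(Y;\F_p)$.
\end{enumerate}
\end{theorem}

Thus $\HFi$ detects the Frobenius map, which cup homology cannot do.
The following consequence shows that no invariant of the cohomology
algebra over $\overline\F_p$ can replace cup homology in the conjecture.

\begin{cor}
\label{cor:Galois}
For every prime $p$, there are three-manifolds $Y$ and $Y'$ with
torsion-free homology such that the algebras $H^*(Y;\F_{p^2})$ and
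$H^*(Y';\F_{p^2})$ are isomorphic, while
$\hf(Y;\F_p)\neq\hf(Y';\F_p)$.
\end{cor}

The mechanism can already be seen in the theta divisor. When
$Y=S^1\times\Sigma$, the torus $\T$ is a circle times the Jacobian of
$\Sigma$. Let $\omega$ be the class of the theta divisor. Cup homology is
computed from multiplication by $\omega$, whereas $\HFi$ is computed
from multiplication by $e^\omega-1$. The classes $\omega^j/j!$ are
integral, but modulo $p$ the class $\omega^p/p!$ need not be a multiple
of $\omega$. For a single two-form, this discrepancy can be removed by a
change of variables. For two of them it cannot, because $\omega^p/p!$
scales by $\lambda^p$ when $\omega$ scales by $\lambda$.

Much was known about the conjecture. Kronheimer and Mrowka~\cite{KM}
described the corresponding monopole Floer group by means of the Dirac
family over $\T$, and they proved the analogous statement in
characteristic zero. Their description, together with the isomorphism of
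Kutluhan, Lee and Taubes~\cite{KLT}, is our starting point. The case of
$S^1\times\Sigma$ was computed in~\cite{KM} and by Jabuka and
Mark~\cite{JM}. Lin and Miller Eismeier~\cite{LM} gave an integral
complex for the monopole group, obtained by adding higher terms to the
cup complex. We borrow their language of twisting elements, and
Theorem~\ref{thm:Primes} shows that their higher terms do change the
homology. The algebra behind our examples is related to the dependence
of tensor products of modular representations on the coproduct;
see~\cite{Conlon} and~\cite{CI}.

The reader should be aware of one conflict with the literature. The main
theorem of Lidman~\cite{Lidman} asserts that $\hf(Y;\F_2)=\hc(Y;\F_2)$ for
all $Y$, and the case $p=2$ of our results contradicts it. Our proofs
make no use of~\cite{Lidman}, and we do not attempt to locate the error
there. Instead, in Subsection~\ref{subsec:Example} we write out an
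example which can be checked by hand. It has $b_1(Y)=14$,
$\hc(Y;\F_2)=5184$ and $\hf(Y;\F_2)\leq5120$. The results at odd primes,
and Theorem~\ref{thm:Integral}, are not affected by this conflict.

The paper has two parts. The first
(Sections~\ref{sec:Twisted}--\ref{sec:Monodromy}) is topological. In
Section~\ref{sec:Twisted} we recall the description of $\HFi$ as a
twisted cohomology group of $\T$, and in Section~\ref{sec:Monodromy} we
bound its rank by that of an explicit Koszul complex. The second part
contains the calculations. Section~\ref{sec:NonSplit} treats the primes
at which the conjecture fails. Section~\ref{sec:Split} treats those at
which it holds, and completes the proof of Theorem~\ref{thm:Primes}.
Integer coefficients are dealt with in Section~\ref{sec:Integral}.

\section{Twisted cohomology}
\label{sec:Twisted}

In this section we describe the model for $\HFi$ used in the rest of
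the paper, and we show that with $\F_p$ coefficients it depends only on
the triple cup product modulo $p$.

Let $k$ be $\Z$ or a field, and let $v$ be a variable of degree $-2$.
For a space $Z$, let $\mathcal C(Z)$ be the differential graded algebra
whose part of degree $r$ is
$$\prod_jC^{r+2j}(Z;k)\,v^j,$$
where $C^*$ denotes normalized singular cochains. We only consider
spaces whose cohomology vanishes in high degrees.

\begin{defn}
A {\em twisting element} on $Z$ is an element
$\xi=\sum_{j\geq1}\xi_jv^j$ of degree one in $\mathcal C(Z)$ satisfying
$d\xi+\xi\xi=0$. Its {\em class} is $[\xi_1]\in H^3(Z;k)$. The
{\em twisted cohomology} $h^*(Z,\xi)$ is the homology of $\mathcal C(Z)$
with respect to the differential $\alpha\mapsto d\alpha+\xi\alpha$.
\end{defn}

Filtering by powers of $v$ gives a convergent spectral sequence with
\begin{equation}
\label{eq:SS}
E_1=H^*(Z;k)[v,v^{-1}],\qquad d_1=[\xi_1]\,v,
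\end{equation}
in which $d_r$ maps a subquotient of $H^iv^s$ to a subquotient of
$H^{i+2r+1}v^{s+r}$. Twisting elements pull back under continuous maps,
and relative groups are defined using relative cochains. Comparing
spectral sequences, we see that a map which induces an isomorphism on
ordinary cohomology does so on twisted cohomology as well. In
particular, the theory has long exact sequences and excision. Applying
the comparison to the two ends of a cylinder, we also see that pulling
back $\xi$ by two homotopic maps gives isomorphic groups and spectral
sequences, by an isomorphism which is the identity on $E_1$.

If $g=1+\sum_{j\geq1}g_jv^j$ has degree zero, then left multiplication
by $g$ identifies the complex twisted by $\xi$ with the one twisted by
$g\xi g^{-1}-(dg)g^{-1}$. We call these two twisting elements {\em gauge
equivalent}. The identification is the identity on $E_1$, and gauge
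equivalence is preserved by pull-back.

\begin{lemma}
\label{lemma:Gauge}
If $H^i(Z;k)=0$ for all even $i\geq6$, then every element of $H^3(Z;k)$ is
the class of a twisting element. If $H^i(Z;k)=0$ for all odd $i\geq5$,
then any two twisting elements with the same class are gauge equivalent.
\end{lemma}

\begin{proof}
The equation for $\xi$ reads $d\xi_j=-\sum_{0<i<j}\xi_i\xi_{j-i}$. If it
holds for all smaller indices, then its right-hand side is a cocycle of
degree $2j+2$. This proves the first claim by induction.

For the second, suppose that $\xi$ and $\xi'$ agree modulo $v^j$. Then
$\xi_j-\xi_j'$ is a cocycle of degree $2j+1$, so by hypothesis it is a
coboundary $db$. Acting on $\xi$ by $1+bv^j$ makes the two agree modulo
$v^{j+1}$. The product of these gauge transformations converges
$v$-adically.
\end{proof}

Identify $S^3$ with $SU(2)$. Fix a generator $[S^3]$ of $H^3(S^3;\Z)$, and
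an integral twisting element $\xi_S$ with this class. For a map
$\zeta\colon Z\to S^3$, we write $h^*(Z,\zeta)$ for $h^*(Z,\zeta^*\xi_S)$.

Every class $\mu\in H^3(\T;\Z)$ has the form $\zeta^*[S^3]$. To see this,
choose a basis of $H$ and write $\mu$ as a sum of signed monomials. A
monomial is realized by projecting to a coordinate three-torus and
collapsing its two-skeleton to the identity of $SU(2)$. Since the class
$[S^3]$ is primitive, the pointwise product of these maps realizes
$\mu$. We call such a product a {\em standard map} for $\mu$.

We can now state the input from Floer theory.

\begin{theorem}[Kronheimer--Mrowka; Kutluhan--Lee--Taubes]
\label{thm:KM}
Let $\spinc$ be a torsion $\SpinC$ structure on $Y$, let $\F$ be a field,
and let $\zeta\colon\T\to S^3$ be any map with $\zeta^*[S^3]=\mu_Y$. Then
the rank of $\HFi(Y,\spinc;\F)$ over $\F[U,U^{-1}]$ equals the rank of
$h^*(\T,\zeta;\F)$ over $\F[v,v^{-1}]$.
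\end{theorem}

This statement is assembled from the following published results.
By~\cite{KLT}, the group $\HFi(Y,\spinc)$ is is isomorphic over $\Z$ to the
monopole group $\overline{HM}_*(Y,\spinc)$.
By~\cite[Theorem~35.1.1]{KM}, the latter is the coupled Morse homology of
the Dirac family over $\T$, which depends only on the class of the
family in $K^1(\T)$. The Chern character of this class is $\pm\mu_Y$.
Since $K^1(\T)$ is torsion-free, the class is therefore pulled back by
$\zeta$ from a generator of $K^1(SU(2))$. Finally, the coupled homology
of a family pulled back from $SU(2)$ is computed by the simplicial chains
of the base, with the differential deformed by cap product with the
pull-back of a generating three-cocycle (see~\cite[\S34]{KM}, and
also~\cite{LM}). The dual of that complex is the restriction of ours
from singular to simplicial cochains, and this restriction is a
quasi-isomorphism by~\eqref{eq:SS}. The sign of $\mu_Y$ is immaterial,
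as $v$ can be replaced by $-v$.

It follows that $\hf(Y;\F)$ depends only on the form $\mu=\mu_Y$, and we
also write it as $\hf(\mu;\F)$. By duality, $\hc(\mu;\F)$ is the
dimension of the homology of $\Lambda^*H^*\otimes\F$ with respect to
multiplication by $\mu$. This is the rank of the $E_2$ term
of~\eqref{eq:SS}, so $\hf\leq\hc$. Both ranks are multiplicative under
direct sums of forms. For $\hf$, this is the K\"unneth formula for
connected sums~\cite[\S6]{Properties}.

\begin{prop}
\label{prop:ModP}
If $\mu\equiv\mu'\pmod p$, then $\hf(\mu;\F_p)=\hf(\mu';\F_p)$.
\end{prop}

\begin{proof}
Write $\mu'=\mu+p\nu$, and choose maps $\zeta$ and $\eta$ realizing $\mu$
and $\nu$. Consider the two maps $S^3\times S^3\to S^3$ given by
$(a,b)\mapsto a$ and $(a,b)\mapsto ab^p$. The pull-backs of $\xi_S$ under
these maps have the same class modulo $p$. By Lemma~\ref{lemma:Gauge},
they are gauge equivalent over $\F_p$. Pulling back further by
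$(\zeta,\eta)$, we find that
$h^*(\T,\zeta;\F_p)\cong h^*(\T,\zeta\eta^p;\F_p)$. The map $\zeta\eta^p$
realizes $\mu'$.
\end{proof}

\section{Monodromy}
\label{sec:Monodromy}

We now consider forms for which $\T$ fibers over a smaller torus, with
untwisted fibers. The goal is Proposition~\ref{prop:Koszul}. It is
obtained by computing the monodromy of the cohomology of the fiber.

Let $Z$ be a finite complex, and let $g\colon Z\to\Omega S^3$ be a map. Its
adjoint $\widehat g\colon Z\times[0,1]\to S^3$ is constant on both ends,
so the twisting element vanishes there. Restriction to the two ends
gives isomorphisms
$$\rho_0,\rho_1\colon h^*(Z\times[0,1],\widehat g)\longrightarrow
H^*(Z)[v,v^{-1}].$$
Both commute with right multiplication by classes in $H^*(Z)$. Hence the
monodromy $\rho_1\rho_0^{-1}$ is multiplication by a class of degree zero,
$$c(g)=1+c_1(g)v+c_2(g)v^2+\dots,\qquad c_j(g)\in H^{2j}(Z).$$
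This construction is natural in $Z$ and in the coefficient ring. In
particular, $c(g)$ depends only on the homotopy class of $g$. Cutting the
interval in two shows that $c(g*g')=c(g)c(g')$, where $*$ denotes
concatenation of loops.

\begin{lemma}
\label{lemma:Exp}
The class $c_1(g)$ corresponds, up to a universal sign, to
$\widehat g^*[S^3]$ under the isomorphism
$H^2(Z;\Z)\cong H^3(Z\times[0,1],Z\times\{0,1\};\Z)$. Moreover,
$j!\,c_j(g)=c_1(g)^j$.
\end{lemma}

\begin{proof}
Write $\xi=\widehat g^*\xi_S$. Choose a two-cochain $b$ on $Z\times[0,1]$
which vanishes on $Z\times\{0\}$ and satisfies $db=-\xi_1$. Since the pair
$(Z\times[0,1],Z\times\{0\})$ is acyclic, $1+bv$ extends to a twisted
cocycle which restricts to $1$ on $Z\times\{0\}$. So $c_1(g)$ is
represented by the restriction of $b$ to $Z\times\{1\}$. This proves the
first claim.

By naturality, $c_j$ is pulled back from a class in
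$H^{2j}(\Omega S^3;\Z)$. Recall that $H_*(\Omega S^3;\Z)$ is a polynomial
ring on a generator of degree two~\cite{James}. Thus
$H^{2j}(\Omega S^3;\Z)$ is detected by the map
$(S^2)^j\to\Omega S^3$ which concatenates $j$ copies of the generating
sphere. On $(S^2)^j$, multiplicativity gives $c=\prod_{i=1}^j(1+u_iv)$,
where $u_i$ is pulled back from the $i$-th factor and $u_i^2=0$. Hence
$c_1^j=j!\,u_1\cdots u_j=j!\,c_j$.
\end{proof}

Let $W$ be a free module over a commutative ring, and let
$\omega\in\Lambda^2W$. If $\omega=\sum y_i$ is a sum of decomposable
forms, put
$$e^\omega=\prod_i(1+y_i)=\sum_{j\geq0}\gamma_j(\omega),\qquad
\gamma_j(\omega)\in\Lambda^{2j}W.$$
The $\gamma_j$ are the usual divided powers. Over a torsion-free ring,
$\gamma_j(\omega)=\omega^j/j!$. It follows by universality that, over any
ring, they are independent of the decomposition of $\omega$ and commute
with change of rings, and that
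$$e^{\omega+\omega'}=e^\omega e^{\omega'},\qquad
\gamma_j(\lambda\omega)=\lambda^j\gamma_j(\omega).$$

\begin{prop}
\label{prop:Koszul}
Suppose that $H=X\oplus K$ and $\mu=\sum_{i=1}^dx_i\wedge\omega_i$, where
$x_1,\dots,x_d$ is a basis of $X^*$ and $\omega_i\in\Lambda^2K^*$. Let $\F$
be a field, and put $R=\Lambda^*K^*\otimes\F$. Then $\hf(\mu;\F)$ is at
most the dimension of the homology of the Koszul complex
\begin{equation}
\label{eq:Koszul}
\Lambda^*X^*\otimes R,\qquad
\delta=\sum_{i=1}^dx_i\wedge(e^{\omega_i}-1).
\end{equation}
Equality holds when $d=1$.
\end{prop}

\begin{proof}
Write $\T=\T_X\times\T_K$, and let $\zeta$ be a standard map for $\mu$.
Each monomial of $\mu$ contains one of the $x_i$, so $\zeta$ is constant
on $\{0\}\times\T_K$.

Filter $\T$ by the preimages of the skeleta of $\T_X$. The usual
construction of the Serre spectral sequence uses only exact sequences,
excision and homotopy invariance, so it applies to twisted cohomology.
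It gives a spectral sequence converging to $h^*(\T,\zeta;\F)$, whose $E_2$
term is the cohomology of $\T_X$ with coefficients in the local system
formed by the twisted cohomology groups of the fibers.

The stalk of this local system at $0$ is $R[v,v^{-1}]$. The restriction of
$\zeta$ to the product of the $i$-th circle with $\T_K$ is adjoint to a map
$g_i\colon\T_K\to\Omega S^3$, and it pulls $[S^3]$ back to
$x_i\wedge\omega_i$. The cohomology of $\T_K$ is torsion-free, so
Lemma~\ref{lemma:Exp} shows that the monodromy around this circle is
multiplication by $\sum_j\gamma_j(\omega_i)(\epsilon v)^j$. Here
$\epsilon=\pm1$ is independent of $i$.

The cohomology of a $d$-torus with coefficients in a local system with
monodromies $T_1,\dots,T_d$ is computed by the Koszul complex of the
operators $T_i-1$. Setting $v=\epsilon$, which does not change ranks, we
obtain~\eqref{eq:Koszul}. When $d=1$, there is no room for further
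differentials.
\end{proof}

We compare this complex with the cup complex. In the setting of the
proposition, define two ideals of $R$ by
$$I=(\omega_1,\dots,\omega_d),\qquad
J=(e^{\omega_1}-1,\dots,e^{\omega_d}-1).$$
The {\em leading term} of a non-zero element of $R$ is its non-zero
homogeneous component of lowest degree.

\begin{cor}
\label{cor:Criterion}
If some element of $J$ has a leading term which does not lie in $I$, then
$\hf(\mu;\F)<\hc(\mu;\F)$.
\end{cor}

\begin{proof}
Give each $x_i$ weight $-2$, and give elements of $R$ their degree as
weight. Then $\delta$ does not decrease weight, and its
weight-preserving part is multiplication by $\mu$. Both operators raise
the degree in the $x_i$ by exactly one. So in each such degree, the
homology of $\delta$ has dimension at most that of the homology of
multiplication by $\mu$.

In the top degree $d$, these two groups are $R/J$ and $R/I$. The leading
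terms of elements of $J$ span an ideal which contains $I$ and has the same
dimension as $J$. By hypothesis the containment is strict, so
$\dim R/J<\dim R/I$. Now apply Proposition~\ref{prop:Koszul}.
\end{proof}

\section{Calculations when $f$ does not split}
\label{sec:NonSplit}

In this section we prove the second part of Theorem~\ref{thm:Split}. The
following elementary fact explains the bound on $m$.

\begin{lemma}
\label{lemma:Divided}
Let $\F$ be a field of characteristic $p$, and let
$\Omega=\sum_{j=1}^mz_j\wedge a_j$ in the exterior algebra over $\F$ on
$z_1,a_1,\dots,z_m,a_m$. If $m\geq2p-1$, then $\gamma_p(\Omega)$ does not
lie in the ideal generated by $\Omega$.
\end{lemma}

\begin{proof}
Setting the extra variables to zero, we may assume that $m=2p-1$. For
$A\subset\{1,\dots,m\}$, let $y_A=\prod_{j\in A}z_j\wedge a_j$. Let $\ell$ be
the linear functional which takes the value $1$ on each $y_A$ with
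$|A|=p$, and which vanishes on all the other monomials.

The product of $\Omega$ with a monomial can involve such a $y_A$ only if
that monomial is $\pm y_B$ with $|B|=p-1$. In this case
$\ell(\Omega\,y_B)=m-(p-1)=p=0$. So $\ell$ vanishes on the ideal. On the
other hand,
$$\ell(\gamma_p(\Omega))=\binom{2p-1}{p}\equiv1\pmod p.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Split}, part (2)]
Ranks are unchanged by extension of the field, so we work over
$\F=\overline\F_p$. Since $f$ has distinct roots, there are $d$ ring
homomorphisms $\sigma\colon\Ord\to\F$. They identify $\Ord\otimes\F$ with
$\F^d$, and the trace with the sum of the coordinates. Thus
$H^*\otimes\F$ has a basis $\{x_\sigma,z_{\sigma j},a_{\sigma j}\}$ in which
\begin{equation}
\label{eq:Diagonal}
\mu=\sum_\sigma x_\sigma\wedge\Omega_\sigma,\qquad
\Omega_\sigma=\sum_{j=1}^mz_{\sigma j}\wedge a_{\sigma j}.
\end{equation}

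We apply Corollary~\ref{cor:Criterion} with $X=\Ord$ and
$K=\Ord^m\oplus\Ord^m$. The algebra $R$ is the tensor product of the
exterior algebras $R_\sigma$ on the variables $z_{\sigma j},a_{\sigma j}$.
The contraction of $\mu$ with an element $x\in\Ord$ is
$$\omega_x=\sum_\sigma\sigma(x)\,\Omega_\sigma .$$
The forms $\omega_i$ of Proposition~\ref{prop:Koszul} are the $\omega_x$,
as $x$ runs through the integral basis $1,t,\dots,t^{d-1}$ of $\Ord$. The
Vandermonde matrix $(\sigma(t^i))$ is invertible, so $I$ is generated by
the $\Omega_\sigma$. Therefore
\begin{equation}
\label{eq:Quotient}
R/I\cong\bigotimes_\sigma R_\sigma/(\Omega_\sigma).
\end{equation}

Since $f$ does not split modulo $p$, there is a homomorphism $\tau$ for
which $\lambda=\tau(t)$ does not lie in $\F_p$. Write $\Omega=\Omega_\tau$,
and let
$$r=\prod_{\sigma\neq\tau}z_{\sigma1}\wedge\dots\wedge z_{\sigma m}.$$
This element annihilates every monomial of $\Omega_\sigma$ for
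$\sigma\neq\tau$. Hence $r\,e^{\omega_x}=r\,e^{\tau(x)\Omega}$. Taking $x=1$
and $x=t$, we see that $J$ contains
$$r\,(e^{\Omega}-1)\qquad\text{and}\qquad r\,(e^{\lambda\Omega}-1).$$

Let $E(s)=\sum_{j=0}^{p-2}s^j/(j+1)!$. For any $\kappa\in\F$, the element
$E(\kappa\Omega)$ is a unit with constant term $1$, and
$$e^{\kappa\Omega}-1=\kappa\Omega\,E(\kappa\Omega)+\kappa^p\gamma_p(\Omega)+\dots,$$
where the dots stand for terms of degree greater than $2p$. It follows
that $J$ contains
\begin{equation}
\label{eq:Element}
r\left(\frac{e^{\lambda\Omega}-1}{E(\lambda\Omega)}
-\lambda\,\frac{e^{\Omega}-1}{E(\Omega)}\right)
=r\,\big((\lambda^p-\lambda)\,\gamma_p(\Omega)+\dots\big).
\end{equation}
As $\lambda\notin\F_p$, the coefficient $\lambda^p-\lambda$ is not zero.

It remains to check that $r\,\gamma_p(\Omega)$ is not zero
in~\eqref{eq:Quotient}, and this can be done one factor at a time. The
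monomial $z_{\sigma1}\wedge\dots\wedge z_{\sigma m}$ does not lie in
$(\Omega_\sigma)$, because each monomial appearing in an element of that
ideal contains one of the $a_{\sigma j}$. Also
$\gamma_p(\Omega)\notin(\Omega)$, by Lemma~\ref{lemma:Divided}. So the
leading term of~\eqref{eq:Element} lies outside $I$, and
Corollary~\ref{cor:Criterion} applies.
\end{proof}

\subsection{An example}
\label{subsec:Example}

Take $p=2$, $f=t^2+t+1$ and $m=3$, so that $b_1(Y)=14$. Work over
$\F_4=\F_2(\lambda)$. Then $R=R_1\otimes R_2$, where each factor is an
exterior algebra on six generators, and the two forms are
$$\omega_1=\Omega_1+\Omega_2,\qquad
\omega_t=\lambda\Omega_1+\lambda^2\Omega_2.$$

For a Koszul complex $R\to R^2\to R$, the Euler characteristic vanishes,
and the two outer homology groups are dual to one another under the
Poincar\'e pairing on $R$. So the homology of the cup complex has
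dimension $4\dim R/I$, and that of~\eqref{eq:Koszul} has dimension
$4\dim R/J$.

In characteristic two, multiplication by $\Omega_i$ has ranks
$1,6,14,6,1$ on the parts of $R_i$ of degrees $0,1,2,3,4$. Thus
$\dim R_i/(\Omega_i)=64-28=36$, and
$$\hc(Y;\F_2)=4\cdot36^2=5184.$$

Now let $r\in R_1$ be any of the eight monomials which contain exactly one
letter from each pair $\{z_j,a_j\}$. Writing
$\gamma_j=\gamma_j(\Omega_2)$, we have
\begin{align*}
r\,(e^{\omega_1}-1)&=r\,(\Omega_2+\gamma_2+\gamma_3),\\
r\,(e^{\omega_t}-1)&=r\,(\lambda^2\Omega_2+\lambda\gamma_2+\gamma_3).
\end{align*}
Eliminating $\Omega_2$ gives an element of $J$ with leading term
$r\gamma_2$. Exchanging the roles of $R_1$ and $R_2$ gives eight more. These
sixteen leading terms are linearly independent modulo $I$,
by~\eqref{eq:Quotient} and Lemma~\ref{lemma:Divided}. Hence
$$\hf(Y;\F_2)\leq4\,(36^2-16)=5120.$$

\begin{remark}
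Both ranks are multiplicative under connected sum. So for each prime $p$,
the ratio $\hf(Y;\F_p)/\hc(Y;\F_p)$ can be made arbitrarily small.
\end{remark}

\section{Calculations at split primes and large primes}
\label{sec:Split}

We turn to the cases in which the two ranks agree, beginning with that
of a single two-form (compare~\cite{JM}).

\begin{lemma}
\label{lemma:OneForm}
If $\mu=c\,x\wedge\sum_{j=1}^mz_j\wedge a_j$ for an integer $c$, where
$x,z_1,a_1,\dots,z_m,a_m$ is a basis of $H^*$, then
$\hf(\mu;\F)=\hc(\mu;\F)$ for every field $\F$.
\end{lemma}

\begin{proof}
Put $y_j=c\,z_j\wedge a_j$ and $\omega=\sum y_j$. Define an algebra
endomorphism $\Phi$ of $R$ by
$$\Phi(z_j)=z_j\prod_{i<j}(1+y_i),\qquad\Phi(a_j)=a_j.$$
It is the identity modulo terms of higher degree, so it is an
automorphism. By telescoping,
$$\Phi(\omega)=\sum_jy_j\prod_{i<j}(1+y_i)=e^\omega-1.$$
Thus multiplication by $\omega$ and multiplication by $e^\omega-1$ have the
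same rank. The lemma follows from the case $d=1$ of
Proposition~\ref{prop:Koszul}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Split}, part (1)]
When $f$ splits, the basis in Equation~\eqref{eq:Diagonal} is defined over
$\F_p$. After rescaling one of the $x_\sigma$, it differs from the reduction
of an integral basis by a matrix of determinant one. The map
$SL_n(\Z)\to SL_n(\F_p)$ is onto, so the rescaled basis lifts to a basis of
$H^*$. Hence $\mu$ is congruent modulo $p$ to a direct sum of forms of the
kind considered in Lemma~\ref{lemma:OneForm}. The result now follows from
Proposition~\ref{prop:ModP} and the multiplicativity of the two ranks.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Galois}]
Let $m=2p-1$, and let $f$ be a monic quadratic polynomial which is
irreducible modulo $p$. Take $Y=Y(f,m)$, and let $Y'$ be the connected sum
of two copies of $S^1\times\Sigma$, where $\Sigma$ has genus $m$. By
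Equation~\eqref{eq:Diagonal}, their triple cup products are isomorphic
over $\F_{p^2}$. By Poincar\'e duality, so are their cohomology algebras.
Using Theorem~\ref{thm:Split} and Lemma~\ref{lemma:OneForm}, we obtain
$$\hf(Y;\F_p)<\hc(Y;\F_p)=\hc(Y';\F_p)=\hf(Y';\F_p).\qedhere$$
\end{proof}

For large primes, the higher differentials are ruled out by a weight
argument.

\begin{prop}
\label{prop:Large}
If $b_1(Y)<2p$, then $\hf(Y;\F_p)=\hc(Y;\F_p)$.
\end{prop}

\begin{proof}
All coefficients are in $\F_p$. Let $S^3_{(p)}$ be the localization of $S^3$
at $p$. By Lemma~\ref{lemma:Gauge}, we may assume that $\xi_S$ is pulled
back from $S^3_{(p)}$. By Serre's theorem~\cite{Serre},
$\pi_i(S^3_{(p)})=0$ for $3<i<2p$. Since $\dim\T<2p$, a map
$\T\to S^3_{(p)}$ is determined up to homotopy by its effect on third
cohomology with $\Z_{(p)}$ coefficients.

Let $\zeta$ realize $\mu_Y$, and put $\xi=\zeta^*\xi_S$. Let $a$ be an
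integer which generates $\F_p^\times$, let $[a]\colon\T\to\T$ be
multiplication by $a$, and let $D\colon S^3\to S^3$ have degree $a^3$. The
maps $\zeta\circ[a]$ and $D\circ\zeta$ both pull $[S^3]$ back to $a^3\mu_Y$.
So they become homotopic in $S^3_{(p)}$. Moreover, by
Lemma~\ref{lemma:Gauge}, $D^*\xi_S$ is gauge equivalent to the twisting
element obtained from $\xi_S$ by substituting $a^3v$ for $v$.

Thus the spectral sequence~\eqref{eq:SS} for $[a]^*\xi$ is isomorphic to
the one for $\xi$ with $a^3v$ substituted for $v$, by an isomorphism which
is the identity on $E_1$. Composing $[a]^*$, this isomorphism, and the
substitution $v\mapsto a^{-3}v$, we obtain an automorphism of the spectral
sequence for $\xi$. It acts on $H^i(\T)\,v^s$ as the scalar $a^{i-3s}$.

The differential $d_r$ changes $i-3s$ by $(2r+1)-3r=1-r$. Since it
commutes with the automorphism, it vanishes unless $p-1$ divides $r-1$.
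So $d_r=0$ for $1<r<p$. For $r\geq p$, it vanishes because
$2r+1>\dim\T$. Hence $E_2=E_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Primes}]
The first statement is Proposition~\ref{prop:Large}. For the second, let
$m=2q-1$ and $b=2(2m+1)=8q-2$. By the Chinese remainder theorem, there is a
monic quadratic polynomial $f$ which is irreducible modulo each prime in
$S$, and which is congruent to $t(t-1)$ modulo every other prime
$p\leq b/2$. Let $Y=Y(f,m)$. Theorem~\ref{thm:Split} shows that a prime
$p\leq b/2$ lies in $S(Y)$ exactly when it lies in $S$.
Proposition~\ref{prop:Large} shows that no larger prime lies in $S(Y)$.
\end{proof}

\section{Integer coefficients}
\label{sec:Integral}

A drop in rank modulo $p$ does not immediately contradict
Conjecture~\ref{conj:OS} over $\Z$, since it could be caused by
non-trivial extensions in the integral spectral sequence. In this section
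we exclude that possibility, by forming connected sums in which the
torsion grows faster than the free part. For a finitely generated abelian
group $A$, let $p^{t(A)}$ be the order of its $p$-primary torsion
subgroup.

\begin{lemma}
\label{lemma:Extensions}
Suppose that $A$ has rank $\rho$, and has a filtration with $L$ graded
pieces. Let $G$ be the associated graded group, and suppose that the
$p$-primary torsion of $G$ is annihilated by $p^e$. Then
$t(G)\leq t(A)+eL\rho$.
\end{lemma}

\begin{proof}
Give $\Tors A$ and $A/\Tors A$ the induced filtrations. Each graded piece
$G_i$ fits into an exact sequence
$$0\longrightarrow\mathrm{gr}_i(\Tors A)\longrightarrow G_i\longrightarrow
\mathrm{gr}_i(A/\Tors A)\longrightarrow0.$$
Every subgroup of the last group is generated by $\rho$ elements. So the
image in it of the $p$-primary torsion of $G_i$ has order at most
$p^{e\rho}$. Now sum over $i$.
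\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Integral}]
Suppose that the conjecture holds for all three-manifolds. We set $U=1$,
so that all the complexes become $\Z/2$-graded complexes of finitely
generated free abelian groups. Such a complex is determined up to homotopy
equivalence by its homology. We suppress grading shifts.

Fix a prime $p$, and a manifold $Y$ with $p\in S(Y)$. Let $P$ be a manifold
with $b_1(P)=3$ whose triple cup product is $p$ times a generator. Its cup
complex is $\Z^6\oplus M$, where $M$ is the complex
$\Z\xrightarrow{\,p\,}\Z$. By the conjecture, $\HFi(P)$ contains $\Z/p$ as
the bottom term of its filtration, with quotient $\Z^6$. So the Floer
complex of $P$ is also homotopy equivalent to $\Z^6\oplus M$. Since
$M\otimes M\simeq M\oplus M$, we have
$$(\Z^6\oplus M)^{\otimes n}\simeq\Z^{6^n}\oplus M^{N},\qquad
N=\tfrac12(8^n-6^n).$$

Let $Y_n$ be the connected sum of $Y$ with $n$ copies of $P$. By the
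K\"unneth formula~\cite[\S6]{Properties}, and its evident analogue for cup
complexes,
\begin{align*}
\HFi(Y_n)&\cong\HFi(Y)^{6^n}\oplus\HFi(Y;\F_p)^N,\\
\HCi(Y_n)&\cong\HCi(Y)^{6^n}\oplus\HCi(Y;\F_p)^N.
\end{align*}
Therefore
$$t(\HCi(Y_n))-t(\HFi(Y_n))=N\big(\hc(Y;\F_p)-\hf(Y;\F_p)\big)+O(6^n),$$
which grows like a positive multiple of $8^n$.

On the other hand, the conjecture gives a filtration of $\HFi(Y_n)$, with
$b_1(Y_n)+1=O(n)$ graded pieces, whose associated graded group is
$\HCi(Y_n)$. The rank of $\HFi(Y_n)$ is $O(6^n)$, and the exponent of the
torsion of $\HCi(Y_n)$ is bounded independently of $n$. By
Lemma~\ref{lemma:Extensions}, the difference above is $O(n\,6^n)$. For large
$n$ this is a contradiction.
\end{proof}

\end{document}
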